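\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Perf}{\mathsf{Perf}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Vect}{\mathsf{Vect}}
\DeclareMathOperator{\coh}{\mathsf{coh}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\Ac}{\mathsf{Ac}}
\DeclareMathOperator{\Nil}{\mathsf{Nil}}
\DeclareMathOperator{\fib}{\mathsf{fib}}
\DeclareMathOperator{\Sing}{\mathsf{Sing}}
\DeclareMathOperator{\Spec}{\mathsf{Spec}}
\DeclareMathOperator{\Proj}{\mathsf{Proj}}
\DeclareMathOperator{\Cl}{\mathsf{Cl}}
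\DeclareMathOperator{\Pic}{\mathsf{Pic}}
\newcommand{\Db}{\mathsf{D}^{\mathrm b}}
\newcommand{\Kb}{\mathsf{K}^{\mathrm b}}
\newcommand{\Dsg}{\mathsf{D}^{\mathrm{sg}}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\ce}{\mathcal E}
\newcommand{\cg}{\mathcal G}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}
\newcommand{\cm}{\mathcal M}
\newcommand{\cn}{\mathcal N}
\newcommand{\co}{\mathcal O}

\title[Singular varieties and finite-dimensional algebras]{Singular projective varieties as semiorthogonal components of finite-dimensional algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all complex projective varieties with isolated singularities whose derived category is a semiorthogonal component of the derived category of a finite-dimensional algebra. There are exactly two obstructions. The local one is $K_0$-regularity, a vanishing condition on the Du Bois complexes. The global one is a decomposition of the diagonal in homotopy K-theory. The result holds in every dimension and needs no Gorenstein or hypersurface assumption. It extends a theorem of Efimov from smooth to singular varieties, and it shows that the two conditions account for every obstruction to tilting that passes to semiorthogonal components.

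The key step is to prove that the category of acyclic complexes of vector bundles on a $K_0$-regular projective variety is K-regular in \emph{all} degrees. This allows us to factor the diagonal through endomorphism algebras of vector bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Tilting theory turns questions about coherent sheaves into questions about quivers with relations. A tilting object on a projective variety $X$ yields an equivalence
\begin{equation}\label{E:tilting}
\Db(X)\cong\Db(R)
\end{equation}
with a finite-dimensional algebra $R$. If $X$ is singular, then $R$ has infinite global dimension and also describes the singularity category $\Dsg(X)=\Db(X)/\Perf(X)$. Singular examples are constructed in \cite{KKS,Kaw,KP}.

Such examples are rare, and two kinds of obstructions have been found. Kalck, Pavic and Shinder \cite{KPS} showed that \eqref{E:tilting} forces $K_{-1}(X)=0$, which is a global condition. Kalck, Klapproth and Pavic \cite{KKP} used cluster-tilting theory to find local conditions. For instance, on an odd-dimensional Gorenstein variety with a tilting object, every ADE-singularity is a node. This raises the question of what the full list of obstructions is.

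Obstructions coming from K-theory, Hochschild homology or any other additive invariant do not distinguish \eqref{E:tilting} from a semiorthogonal decomposition (SOD)
\begin{equation}\label{E:component}
\Db(R)=\langle\,\cn,\ \Db(X)\,\rangle .
\end{equation}
For smooth $X$, Efimov \cite{Efi} showed that a decomposition \eqref{E:component} exists as soon as the class of the diagonal comes from $K_0(X)\otimes K_0(X)$. The goal of this article is to decide when \eqref{E:component} exists for varieties with arbitrary isolated singularities.

\subsection{A complete set of obstructions}

Recall that $X$ is \emph{$K_0$-regular} if $K_0(X)\cong K_0(X\times\mathbb A^m)$ for all $m$. We write $KH$ for Weibel's homotopy K-theory. If $U\subseteq X$ is the smooth locus, then the structure sheaf $\co_\Delta$ of the diagonal is perfect on $U\times X$.

\begin{thm}\label{T:Main}
Let $X$ be a projective variety over $\C$ with isolated singularities and smooth locus $U$. The following are equivalent.
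\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Db(X)$ is a component of an SOD of $\Db(R)$ for some finite-dimensional algebra $R$.
\item $\Perf(X)$ is a retract of $\Perf(R)$ for some finite-dimensional algebra $R$.
\item Both of the following conditions hold.
\begin{itemize}
\item[\textup{(L)}] $X$ is $K_0$-regular.
\item[\textup{(G)}] The class $[\co_\Delta]\in KH_0(U\times X)$ is in the image of $K_0(U)\otimes K_0(X)$.
\end{itemize}
\end{enumerate}
In this case, the embedding in \textup{(a)} can be chosen such that it preserves perfect complexes and induces a fully faithful functor $\Dsg(X)\to\Dsg(R)$.
\end{thm}

The algebra $R$ is an ordinary algebra, concentrated in degree zero. The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are formal, and the content of the theorem lies in their converses.

\begin{rem}\label{R:Hodge}
Condition (L) is local. By work of Corti\~nas--Haesemeyer--Walker--Weibel, it says that $X$ is seminormal and that its Du Bois complexes satisfy
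\begin{equation}\label{E:DB}
\mathcal H^q\underline\Omega^p_X=0\qquad\text{for all } q\geq\max(p,1),
\end{equation}
see Lemma \ref{L:Hodge}. For isolated hypersurface singularities of dimension $d$, it means that the minimal exponent is at least $\lceil d/2\rceil$, by Shen \cite[Theorem A]{She}. For odd $d$ this leaves only nodes. So the local obstruction to tilting from \cite{KKP} is an instance of (L).

The two conditions are independent. The cuspidal cubic curve satisfies (G) but not (L), and the nodal cubic satisfies (L) but not (G).
\end{rem}

\begin{rem}
The proof of (b)$\Rightarrow$(c) only uses that the noncommutative motive of $X$ is a direct summand of that of $R$. Hence this motivic condition is also equivalent to (a)--(c).
\end{rem}

\subsection{Surfaces, cones and singularity categories}

Conditions (L) and (G) can be checked on a resolution. We give two classifications.

\begin{cor}\label{C:surfaces}
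A normal projective surface $X$ satisfies the conditions of Theorem \ref{T:Main} if and only if it has rational singularities, $\Cl(X)$ is torsion-free and $\mathrm{CH}_0(X)=\Z$.
\end{cor}

The decompositions of Karmazyn--Kuznetsov--Shinder \cite{KKS} need cyclic quotient singularities. Corollary \ref{C:surfaces} allows arbitrary rational singularities. For example, it applies to del Pezzo surfaces with an $E_8$-singularity.

\begin{cor}\label{C:cones}
Let $W$ be a smooth connected projective variety, $\cl$ an ample line bundle, $S=\bigoplus_{m\geq0}H^0(W,\cl^m)$ and $X=\Proj S[z]$ the projective cone. Then $X$ satisfies the conditions of Theorem \ref{T:Main} if and only if
\begin{enumerate}[label=\textup{(\roman*)}]
\item the class of the diagonal in $K_0(W\times W)$ comes from $K_0(W)\otimes K_0(W)$, and
\item $H^q(W,\Omega^p_W\otimes\cl^m)=0$ for all $m\geq1$ and $q\geq\max(p,1)$.
\end{enumerate}
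In this case, the singularity category of the completion $\widehat S$ is a full triangulated subcategory of the singularity category of a finite-dimensional algebra.
\end{cor}

\begin{ex}
Kalck and Pavic \cite{KP} attach finite-dimensional algebras to cones using special exceptional collections on $W$. Corollary \ref{C:cones} needs no exceptional collection. It applies to a Barlow surface $W$, which satisfies (i) by \cite[Remark 4.13]{Sos} and \cite[Section 4]{GO}, with any sufficiently ample $\cl$. Here the exceptional divisor is of general type.
\end{ex}

\begin{rem}
Theorem \ref{T:Main} does not decide whether $X$ itself has a tilting object. We have no control over the complement $\cn$ in \eqref{E:component}, and we do not claim that $R$ is Gorenstein when $X$ is. The theorem shows that any further obstruction to tilting must distinguish a category from its semiorthogonal components.
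\end{rem}

\subsection{Notations and conventions}

Varieties are reduced, separated and of finite type over $\C$. The letter $R$, with or without decorations, denotes a finite-dimensional $\C$-algebra. Modules are right modules unless stated otherwise.

Triangulated categories carry their standard $\C$-linear dg enhancements, and functors between them are quasi-functors. Hom complexes and tensor products are derived. Tensor products of dg categories are completed under cones and summands. We call $\cc$ a \emph{retract} of $\cb$ if there are functors $G\colon\cc\to\cb$ and $F\colon\cb\to\cc$ with $FG\cong\mathrm{id}$. A sequence $\ca\to\cb\to\cc$ is \emph{exact} if $\ca\subseteq\cb$ is thick and $\cb/\ca\to\cc$ is an equivalence up to direct summands.

K-theory is non-connective. For a functor $E$ from dg categories to spectra, $NE(\cd)$ denotes the fibre of $E(\cd\otimes\C[s])\to E(\cd)$, $s\mapsto 0$.

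\subsection{Roadmap}

Section \ref{S:summary} lists four tools and deduces Theorem \ref{T:Main} from them. The tools are proved in Sections \ref{S:prep}--\ref{S:SOD}, one in each section. The singularities have to be isolated only in Section \ref{S:kernels}. The corollaries are proved in Appendix \ref{S:appendix}.

\section{The main tools and the proof of Theorem \ref{T:Main}}\label{S:summary}

Let $X$ be a projective variety and $Z=\Sing(X)$. Let $\cm=\Kb(\Vect X)$ be the homotopy category of bounded complexes of vector bundles, and let $\ca\subseteq\cm$ consist of the acyclic complexes. As $X$ is projective, we have a Verdier localization
\begin{equation}\label{E:AM}
\ca\longrightarrow\cm\xrightarrow{\ L\ }\Perf(X).
\end{equation}
The category $\cm$ is the filtered union of the subcategories $\Kb(\add V)\cong\Perf(\End V)$. Here $V$ runs through the basic vector bundles, and $\End V$ is the ordinary endomorphism algebra, which is finite-dimensional.

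Let $T$ be either $X$ or a finite-dimensional algebra $R$. In the second case, a sheaf on $X\times T$ means a sheaf of $\co_X\otimes R$-modules. We define the category of \emph{kernels}
\[
\ck(T)=\{A\in\Db(\coh X\times T)\mid A\text{ has finite flat dimension over }T\},
\]
and let $\ck_Z(T)$ consist of the kernels supported on $Z\times T$. A kernel $A$ defines a functor $\Phi_A\colon\Perf(X)\to\Perf(T)$. Let $\ck(\cm)$ and $\ck_Z(\cm)$ be the filtered colimits of $\ck(\End V)$ and $\ck_Z(\End V)$ along the induction functors. Then $A\mapsto A\otimes_{\End V}V$ defines a functor
\[
L\colon\ck(\cm)\longrightarrow\ck(X).
\]
By construction, $\Phi_{LA}$ factors through $\Perf(\End V)$.

\subsection*{Outline of the proof}

We first lift the diagonal along $L$ over the smooth locus. The obstruction lies in a negative K-group of $\ca$. Condition (L) identifies this group with its $KH$-version, where the obstruction vanishes by (G). We then extend the lift across $Z$. The result differs from the diagonal by kernels supported on $Z\times X$, and these factor through finite-dimensional algebras too. This gives a retraction. Finally, a square-zero extension and a gluing turn the retraction into an SOD.

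\subsection{Main tools}

\begin{prop}[See Section \ref{S:prep}]\label{P:cones}
The endofunctors of $\Perf(X)$ that factor through $\Perf(R)$ for some $R$ are closed under shifts and cones.
\end{prop}

\begin{prop}[See Section \ref{S:Kreg}]\label{P:Kreg}
If $X$ is $K_0$-regular, then
\[
K(\Perf(Y)\otimes\ca)\longrightarrow KH(\Perf(Y)\otimes\ca)
\]
is an equivalence for every smooth variety $Y$.
\end{prop}

\begin{prop}[See Section \ref{S:kernels}]\label{P:kernels}
Assume that $Z$ is finite.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The restriction $\ck(X)/\ck_Z(X)\to\Perf(U\times X)$ is fully faithful.
\item Every object of $\ck_Z(X)$ is in the essential image of $L$.
\item Let $A_U\in\Perf(U)\otimes\cm$. If $LA_U\in\Perf(U\times X)$ extends to an object of $\ck(X)$, then $A_U$ extends to an object of $\ck(\cm)$.
\end{enumerate}
\end{prop}

\begin{prop}[See Section \ref{S:SOD}]\label{P:SOD}
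If $\Perf(X)$ is a retract of $\Perf(R)$, then there are a finite-dimensional algebra $R'$ and a fully faithful functor $\Db(X)\to\Db(R')$ with a right adjoint. This functor preserves perfect complexes and induces a fully faithful functor $\Dsg(X)\to\Dsg(R')$.
\end{prop}

We also use Thomason's criterion \cite{Tho}. For an exact sequence $\cb'\to\cb\to\cb''$, an object of $\cb''$ is in the essential image of $\cb$ if and only if its class comes from $K_0(\cb)$. For idempotent complete $\cb$, this means that its boundary in $K_{-1}(\cb')$ vanishes.

\subsection{Proof of Theorem \ref{T:Main}}

(a)$\Rightarrow$(b). A component of an SOD is a retract. Pass to the categories of dg modules whose values have finite-dimensional cohomology. This operation is functorial, and it turns $\Db(X)$ and $\Db(R)$ into $\Perf(X)$ and $\Perf(R)$ by the reflexivity results of Kuznetsov--Shinder \cite[Section 6]{KS}.

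(b)$\Rightarrow$(c). Both $K_0$ and $KH$ are invariant under nilpotent extensions of rings, and $R$ modulo its radical is Morita equivalent to a product of copies of $\C$. Hence $K_0(R[s_1,\dots,s_m])=K_0(R)$, and this property passes to retracts. This is (L). For the same reason, $KH_0(\Perf(Y)\otimes\Perf(R))=K_0(Y)\otimes K_0(R)$ for smooth $Y$. Applying the retraction, we see that
\begin{equation}\label{E:strongG}
K_0(Y)\otimes K_0(X)\longrightarrow KH_0(Y\times X)\quad\text{is surjective for every smooth }Y.
\end{equation}
The case $Y=U$ gives (G).

(c)$\Rightarrow$(b). Tensor \eqref{E:AM} with $\Perf(U)$. The boundary maps fit into a commutative square
\[
\begin{array}{ccc}
K_0(U\times X)&\xrightarrow{\ \partial\ }&K_{-1}(\Perf(U)\otimes\ca)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
KH_0(U\times X)&\xrightarrow{\ \partial\ }&KH_{-1}(\Perf(U)\otimes\ca).
\end{array}
\]
Since $K_0(\cm)\to K_0(X)$ is surjective, the lower map kills the image of $K_0(U)\otimes K_0(X)$. By (G), it kills $[\co_\Delta]$. The right vertical map is bijective by (L) and Proposition \ref{P:Kreg}. So Thomason's criterion gives $A_U\in\Perf(U)\otimes\cm$ with $LA_U\cong\co_\Delta|_{U\times X}$.

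As $\co_\Delta\in\ck(X)$, Proposition \ref{P:kernels}(iii) extends $A_U$ to some $A\in\ck(\cm)$. By part (i), $LA$ and $\co_\Delta$ are joined by a roof of morphisms with cones in $\ck_Z(X)$. By part (ii), $\co_\Delta$ is therefore obtained from objects in the image of $L$ by shifts and cones. Proposition \ref{P:cones} shows that $\Phi_{\co_\Delta}=\mathrm{id}$ factors through some $\Perf(R)$.

The implication (b)$\Rightarrow$(a) and the last assertion are Proposition \ref{P:SOD}.\qed

\section{Preparations}\label{S:prep}

\subsection{Bounded t-structures}

We need the following three results.

\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} If $\cd$ has a bounded t-structure, then $K_{-1}(\cd)=0$ (Antieau--Gepner--Heller \cite{AGH}).
\item\label{T2} In this situation, $K_j(\cd)$ is the K-group of the heart for all $j\geq0$ (Barwick \cite{Bar}).
\item\label{T3} Let $\ce$ be an idempotent complete exact category. The subcategory $\Ac(\ce)\subseteq\Kb(\ce)$ of acyclic complexes has a bounded t-structure with
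\[
\tau^{\leq0}C=(\cdots\to C^{-2}\to C^{-1}\to\ker d^0\to0)
\]
(Neeman \cite[Section 2]{Nee}). Exact functors induce t-exact functors.
\end{enumerate}

In particular, $\ca=\Ac(\Vect X)$ has a bounded t-structure. Neeman used this category, for nodal curves, to disprove vanishing conjectures in negative K-theory.

\subsection{Complexes as modules}\label{S:complexes}

Let $C_n$ be the algebra with basis $e_0,\dots,e_n,d_1,\dots,d_n$, where the $e_j$ are orthogonal idempotents, $d_j\in e_{j-1}C_ne_j$ and $d_id_j=0$. Put $R^{(n)}=R\otimes C_n$. A left $R^{(n)}$-module is a complex $N_n\to\dots\to N_0$ of left $R$-modules. A right $R^{(n)}$-module is a complex $M^0\to\dots\to M^n$ of right $R$-modules.

Consider $R$ as a right $R^{(n)}$-module via the surjection $R^{(n)}\to R$ that kills $e_1,\dots,e_n$. It has the projective resolution
\begin{equation}\label{E:resolution}
0\to e_nR^{(n)}\to\dots\to e_1R^{(n)}\to e_0R^{(n)}\to R\to0 .
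\end{equation}
So it is perfect, and $R\otimes_{R^{(n)}}-$ and $\Hom_{R^{(n)}}(R,-)$ send a module to the corresponding complex.

\subsection{Gluing}

Let $\cb_1,\cb_2$ be dg categories and let $\phi(b_1,b_2)$ be a bimodule, contravariant in $b_1\in\cb_1$ and covariant in $b_2\in\cb_2$. The \emph{gluing} along $\phi$, cf.\ \cite[Section 4]{KL}, has objects $(b_1,b_2,\xi)$, where $\xi\in\phi(b_1,b_2)$ is closed of degree $0$. The complex of morphisms to $(b_1',b_2',\xi')$ is the fibre of
\begin{equation}\label{E:gluing}
\cb_1(b_1,b_1')\oplus\cb_2(b_2,b_2')\longrightarrow\phi(b_1,b_2'),\qquad(f_1,f_2)\longmapsto\xi'f_1-f_2\xi .
\end{equation}

\begin{lem}\label{L:gluing}
Let $\cg$ be the gluing of $\Perf(R_1)$ and $\Perf(R_2)$ along a bimodule $\phi$ such that $\phi(R_1,R_2)$ has finite-dimensional cohomology. Then there are a finite-dimensional algebra $R$ and a fully faithful functor $\cg\to\Perf(R)$ with a left adjoint.
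\end{lem}

\begin{proof}
The category $\cg$ is generated by two objects $g_1,g_2$ with endomorphism algebras $R_1,R_2$ and $\Hom(g_2,g_1)=0$. The complex of $R_2$-$R_1$-bimodules $M=\Hom(g_1,g_2)$ is a shift of $\phi(R_1,R_2)$. Truncating a projective resolution and shifting $g_2$, we may assume that $M=(M^0\to\dots\to M^n)$ consists of finite-dimensional bimodules, with $M^j$ projective for $j>0$. Let $\widetilde M$ be the corresponding $R_2$-$R_1^{(n)}$-bimodule, and put
\[
R=\begin{pmatrix}R_2&\widetilde M\\0&R_1^{(n)}\end{pmatrix}.
\]
Consider the projective $R$-modules $Q=(R_2,\widetilde M)$ and $Q_j=e_jR_1^{(n)}$. Let $T$ be the module $R_1$, which is resolved by the $Q_j$ as in \eqref{E:resolution}. We have
\[
\Hom(T,T)=R_1,\quad\Hom(Q,Q)=R_2,\quad\Hom(T,Q)=M,\quad\Hom(Q,T)=0 .
\]
So $\cg$ is equivalent to the thick subcategory generated by $T$ and $Q$.

It remains to show that $\Hom(P,-)|_{\cg}$ is corepresentable for every $P\in\Perf(R)$. Such $P$ form a thick subcategory, which contains $T$ and $Q$. For $j>0$, the functor $\Hom(Q_j,-)$ vanishes on $T$, and its value on $Q$ is the projective left $R_2$-module $M^j$. So it is corepresented by an object of $\add Q$. The remaining case of $Q_0$ follows from \eqref{E:resolution}.
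\end{proof}

\begin{proof}[Proof of Proposition \ref{P:cones}]
Closure under shifts is clear. Let $\alpha\colon F_1G_1\to F_2G_2$ be a morphism, where $G_i\colon\Perf(X)\to\Perf(R_i)$ and $F_i\colon\Perf(R_i)\to\Perf(X)$. Let $\cg$ be the gluing along $\phi(b_1,b_2)=\Hom_X(F_1b_1,F_2b_2)$. The cone of $\alpha$ is the composite
\[
\Perf(X)\to\cg\to\Perf(X),\qquad c\mapsto(G_1c,G_2c,\alpha_c),\qquad(b_1,b_2,\xi)\mapsto\mathsf{Cone}(\xi).
\]
By Lemma \ref{L:gluing}, $\cg$ is a retract of some $\Perf(R)$.
\end{proof}

\section{K-regularity of acyclic complexes of vector bundles}\label{S:Kreg}

The proof of Proposition \ref{P:Kreg} has two parts. We first show that $NK(\ca)=0$. We then use a K\"unneth formula to allow coefficients in a smooth variety.

\subsection{Vanishing of $NK(\ca)$}

The following lemma is known, cf.\ \cite{BL}. We include the argument.

\begin{lem}\label{L:NKt}
If $\cd$ has a bounded t-structure, then $NK_j(\cd)=0$ for $j\geq0$.
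\end{lem}

\begin{proof}
The category $\Nil(\cd)=\cd\otimes\Perf_{\{0\}}(\mathbb A^1)$ consists of the pairs $(d,f)$, where $f$ is an endomorphism of $d\in\cd$ that is nilpotent in the homotopy category. It has a bounded t-structure for which the forgetful functor is t-exact. Its heart consists of the nilpotent endomorphisms in the heart of $\cd$. By \ref{T1}, \ref{T2} and Quillen's d\'evissage, the functor $d\mapsto(d,0)$ induces isomorphisms on $K_i$ for all $i\geq-1$. On the other hand, the localization sequence for $\mathbb P^1\setminus\{0\}\subseteq\mathbb P^1$ and the projective bundle formula give
\[
K_{j-1}(\Nil\cd)\cong K_{j-1}(\cd)\oplus NK_j(\cd).\qedhere
\]
\end{proof}

\begin{cor}\label{C:NKA}
If $X$ is $K_0$-regular, then $NK_j(\ca)=0$ for all $j\in\Z$.
\end{cor}

\begin{proof}
For $j\geq0$, use \ref{T3} and Lemma \ref{L:NKt}. For $j<0$, use the exact sequence
\[
NK_{j+1}(X)\to NK_j(\ca)\to NK_j(\cm).
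\]
The left group vanishes, because $K_0$-regularity implies $K_i$-regularity for all $i\leq0$ (Vorst, Dayton--Weibel; see \cite[Section 2.4]{She}). The right group is a filtered colimit of the groups $NK_j(\End V)$. These vanish, since K-groups of non-positive degree are invariant under nilpotent extensions.
\end{proof}

\subsection{A K\"unneth formula}

The next lemma is modelled on the formula for $N^pK$ in \cite{CHWW}. We need a version that is natural with respect to the functor $\cm\to\Perf(X)$.

Let $B$ be a smooth commutative $\C$-algebra with units $t_1,\dots,t_r$ such that the forms $d\log t_i$ are a basis of $\Omega^1_{B/\C}$. For each $w\geq1$, the $w$-th powers span $B$. Choose a subset $\Sigma_w\subseteq B$ such that $(b^w)_{b\in\Sigma_w}$ is a $\C$-basis of $B$.

Let $HN$ be negative cyclic homology over $\Q$, let $K^{\inf}$ be the fibre of the trace $K\to HN$, and let $E\in\{K^{\inf},K,HN\}$. All three are modules over K-theory. For $b\in B$ and $I\subseteq\{1,\dots,r\}$, let
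\[
\mu_{b,I}\colon NE_{j-|I|}(\cd)\longrightarrow NE_j(\cd\otimes B)
\]
be base change along $\C[s]\to B[s]$, $s\mapsto bs$, followed by multiplication with $\prod_{i\in I}\{t_i\}\in K_{|I|}(B)$. These maps come from maps of spectra that are natural in $\cd$ and $E$. They commute with the operator $\sigma$ induced by $s\mapsto2s$.

We call the pair $(E,\cd)$ \emph{good} if the following two conditions hold.
\begin{enumerate}[label=(\arabic*)]
\item The groups $NE_j(\cd)$ and $NE_j(\cd\otimes B)$ are $\Q$-vector spaces. They are the direct sums of the generalized eigenspaces $(-)^{(w)}$ of $\sigma$ with eigenvalues $2^w$, $w\geq1$.
\item For all $j$ and $w$, the maps $\mu_{b,I}$ induce an isomorphism
\[
\bigoplus_{b\in\Sigma_w,\ I}NE_{j-|I|}(\cd)^{(w)}\xrightarrow{\ \sim\ }NE_j(\cd\otimes B)^{(w)} .
\]
\end{enumerate}
By the five lemma, if two terms of a fibre sequence compatible with these operators are good, then so is the third.

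\begin{lem}\label{L:Kunneth}
The pair $(K,\ca)$ is good.
\end{lem}

\begin{proof}
\emph{Step 1: $(HN,\cd)$ is good for every $\cd$.} The reduced mixed complex of $\Q[s]$ is free on $s\Q[s]$. Hence $NHP=0$ and
\[
NHN_{j+1}(\cd)\cong NHC_j(\cd)\cong HH_j(\cd/\Q)\otimes_\Q s\Q[s].
\]
Under this identification, $\mu_{b,I}$ sends $x\otimes s^w$ to $\pm\,x\cdot b^w\,d\log t_I\otimes s^w$. The graded ring $HH_*(B/\Q)=\Omega^*_{B/\Q}$ is free over $HH_*(\C/\Q)=\Omega^*_{\C/\Q}$, with basis $b^w\,d\log t_I$ for $b\in\Sigma_w$ and $I\subseteq\{1,\dots,r\}$. So the claim follows from
\[
HH(\cd\otimes B/\Q)\cong HH(\cd/\Q)\otimes_{HH(\C/\Q)}HH(B/\Q).
\]
In particular, $(K,\cd)$ is good if and only if $(K^{\inf},\cd)$ is good.

\emph{Step 2: $(K,\Perf(Y))$ is good for every variety $Y$.} If $Y$ is smooth, then all groups involved vanish. By \cite{CHSW}, $K^{\inf}$ satisfies cdh descent: it ignores nilpotents and sends abstract blow-up squares to cartesian squares. Such squares are stable under products with $\Spec B[s]$. Resolution of singularities and induction on the dimension show that $(K^{\inf},\Perf(Y))$ is good for all $Y$.

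\emph{Step 3: $(K,\cm)$ is good.} By Goodwillie's theorem \cite{Goo}, $K^{\inf}$ is invariant under nilpotent extensions of $\Q$-algebras. So $(K^{\inf},\Perf(R))$ is good for every finite-dimensional algebra $R$, by the case $Y=\Spec\C$ of Step 2. Hence $(K,\Perf(R))$ is good. Finally, K-theory commutes with filtered colimits.

The lemma follows from Steps 2 and 3 and the exact sequence \eqref{E:AM}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Kreg}]
Corollary \ref{C:NKA} and Lemma \ref{L:Kunneth} give $NK(\ca\otimes B)=0$ for every $B$ as above. A smooth variety $Y$ has a finite open cover by the spectra of such algebras, and their intersections are of the same form. Zariski descent gives $NK(\Perf(Y)\otimes\ca)=0$. Applying this to all $Y\times\mathbb A^m$, we find that $K(\Perf(Y\times\mathbb A^m)\otimes\ca)$ is independent of $m$. The claim follows from the definition of $KH$.
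\end{proof}

\section{Extending kernels across the singular points}\label{S:kernels}

In this section, $Z$ is finite.

\begin{lem}\label{L:localization}
For $T=X$ and for $T=R$, the sequence
\[
\ck_Z(T)\to\ck(T)\to\Perf(U)\otimes\Perf(T)
\]
is exact. Hence so is $\ck_Z(\cm)\to\ck(\cm)\to\Perf(U)\otimes\cm$.
\end{lem}

\begin{proof}
Since $U$ is smooth, a kernel restricts to a perfect complex on $U\times T$. Exterior products of perfect complexes are kernels, and their restrictions generate $\Perf(U)\otimes\Perf(T)$ as a thick subcategory.

Let $j\colon U\to X$ be the inclusion. Cut out each point of $Z$ by local equations. The dual Koszul complexes on their powers yield perfect complexes $\co_X\to C_1\to C_2\to\cdots$ with homotopy colimit $Rj_*\co_U$, such that the cones of $\co_X\to C_i$ are supported on $Z$. Their Tor-amplitudes are uniformly bounded. For kernels $A$ and $A'$, the complexes $C_i\otimes A'$ are therefore uniformly bounded kernels. As $A$ is bounded and coherent,
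\[
H^0\Hom(A|_U,A'|_U)=\varinjlim H^0\Hom(A,C_i\otimes A').
\]
The morphisms $A'\to C_i\otimes A'$ are invertible in $\ck(T)/\ck_Z(T)$. So this formula shows that restriction is full and faithful on the quotient. The last assertion follows by passing to the colimit.
\end{proof}

Let $\co_c=\Gamma(\co_X/\mathcal I_Z^c)$. Let $\ce$ be the additive category of vector bundles on $X$ equipped with a $\C$-linear action of $\co_c$ by endomorphisms, for some $c$. It has two exact structures. In $\ce^{\mathrm{ex}}$, the conflations are the sequences that are exact as sequences of bundles. In $\ce^{\mathrm{sp}}$, they are the sequences that are split exact as sequences of bundles.

\begin{lem}\label{L:support}
The functor $L\colon\ck_Z(\cm)\to\ck_Z(X)$ is a Verdier localization, and its kernel has a bounded t-structure. In particular, it induces an injection on $K_{-1}$.
\end{lem}

\begin{proof}
Let $T=X$ or $T=\End V$. By the Artin--Rees lemma, the bounded complexes supported on $Z\times T$ form the derived category of the abelian category $\coh_Z$ of coherent sheaves supported there. The sheaves in $\coh_Z$ that are flat over $T$ are closed under extensions and kernels of epimorphisms. Every object of $\coh_Z$ is a quotient of such a sheaf, namely of $\co_c\otimes P$ for a vector bundle or projective module $P$. So $\ck_Z(T)$ is the bounded derived category of the exact category of $T$-flat sheaves in $\coh_Z$.

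For $T=X$, this exact category is $\ce^{\mathrm{ex}}$. For $T=\End V$, it is the part of $\ce^{\mathrm{sp}}$ with underlying bundle in $\add V$. Thus $L$ is the canonical functor
\[
\Db(\ce^{\mathrm{sp}})=\Kb(\ce)/\Ac(\ce^{\mathrm{sp}})\longrightarrow\Kb(\ce)/\Ac(\ce^{\mathrm{ex}})=\Db(\ce^{\mathrm{ex}}).
\]
This is a Verdier localization with kernel $\Ac(\ce^{\mathrm{ex}})/\Ac(\ce^{\mathrm{sp}})$.

Now $\Ac(\ce^{\mathrm{sp}})$ is the kernel of the forgetful functor $\Ac(\ce^{\mathrm{ex}})\to\ca$, which is t-exact by \ref{T3}. It follows that the t-structure descends to the quotient. Indeed, only the orthogonality has to be checked. Let $x\leftarrow x'\to y$ be a roof, with $x$ in degrees $\leq0$ and $y$ in degrees $\geq1$. By t-exactness, $\tau^{\leq0}x'\to x$ also becomes invertible in $\ca$. So we may replace $x'$ by $\tau^{\leq0}x'$, and the roof is zero. The last assertion follows from \ref{T1} and the localization sequence.
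\end{proof}

\begin{proof}[Proof of Proposition \ref{P:kernels}]
Parts (i) and (ii) are contained in Lemmas \ref{L:localization} and \ref{L:support}. For (iii), the functor $L$ gives a morphism between the exact sequences of Lemma \ref{L:localization} for $\cm$ and for $X$. The boundary of $[A_U]$ in $K_{-1}(\ck_Z(\cm))$ therefore maps to the boundary of $[LA_U]$ in $K_{-1}(\ck_Z(X))$. The latter is zero by assumption. By Lemma \ref{L:support}, so is the former, and Thomason's criterion applies.
\end{proof}

\section{From retracts to SODs via square-zero extensions}\label{S:SOD}

Let $P$ be the dg endomorphism algebra of a classical generator of $\Perf(X)$. Both left and right dg $P$-modules correspond to complexes of quasi-coherent sheaves on $X$. The modules with finite-dimensional cohomology correspond to $\Db(X)$, see \cite[Section 6]{KS}.

A retraction of $\Perf(R)$ onto $\Perf(X)$ consists of a $P$-$R$-bimodule $A$ that is perfect over $R$, an $R$-$P$-bimodule $V$ that is perfect over $P$, and an isomorphism $A\otimes_RV\cong P$. The functors are $G=-\otimes_PA$ and $F=-\otimes_RV$. If $A$ is also perfect over $P$, then $G$ has a left adjoint. This is automatic for smooth $X$. For singular $X$, we have to change the algebra.

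\begin{lem}\label{L:perfect}
If $\Perf(X)$ is a retract of $\Perf(R)$ for some $R$, then $R$ and the retraction can be chosen such that $G$ has a left adjoint.
\end{lem}

\begin{proof}
View $A$ as a bounded complex of coherent $\co_X\otimes R$-modules, and resolve it by finite sums of sheaves $\co_X(a)\otimes R$. For $m\gg0$, brutal truncation gives a triangle of bimodules
\begin{equation}\label{E:syzygy}
\Omega\to A_0\to A\to\Omega[1],
\end{equation}
in which $A_0$ is perfect over $P$ and $\Omega$ is a sheaf placed in degree $-m$. The functor $V\otimes_P-=R\Gamma(X,V\otimes-)$ has finite cohomological amplitude. So for $m\gg0$, the object $N=V\otimes_P\Omega$ is represented by a complex $N_n\to\dots\to N_0$ of finite-dimensional $R$-bimodules in degrees $[-n,0]$. We have $A\otimes_RN\cong\Omega$.

Put $\widetilde R=R^{(n)}$. Let $\widetilde N$ be the left $\widetilde R$-module corresponding to this complex. Let $\widetilde R$ act through $\widetilde R\to R$ on the right of $\widetilde N$, $A$ and $\Omega$, and on the left of $V$. By Section \ref{S:complexes}, $A$ is perfect over $\widetilde R$, and
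\[
A\otimes_{\widetilde R}\widetilde N\cong A\otimes_RN\cong\Omega,\qquad A\otimes_{\widetilde R}V\cong A\otimes_RV\cong P .
\]
Replace $A$ by a cofibrant $P$-$\widetilde R$-bimodule. The last map in \eqref{E:syzygy} is then represented by a closed bimodule map $\delta\colon A\to A\otimes_{\widetilde R}\widetilde N$ of degree one.

Let $R'=\widetilde R\ltimes\widetilde N$ be the trivial extension, which is an ordinary finite-dimensional algebra. Extend $\delta$ to an $R'$-linear endomorphism of $A\otimes_{\widetilde R}R'$, and define the $P$-$R'$-bimodule
\[
A'=\big(A\otimes_{\widetilde R}R',\ d+\delta\big).
\]
As a $P$-module, $A'$ is the fibre of $A\to\Omega[1]$. So it is isomorphic to $A_0$, and hence perfect.

Over $\widetilde R$, the complex $A$ is homotopy equivalent to a bounded complex $A_1$ of finitely generated projective modules. The perturbation $\delta$ takes values in $A'\widetilde N$, and $\widetilde N^2=0$. So the homological perturbation lemma applies. It shows that $A'$ is homotopy equivalent over $R'$ to $A_1\otimes_{\widetilde R}R'$ with a perturbed differential. Thus $A'$ is perfect and K-projective over $R'$. In particular, $A'\otimes_{R'}\widetilde R\cong A$. If $R'$ acts on $V$ through $\widetilde R$, we obtain $A'\otimes_{R'}V\cong P$. So $(R',A',V)$ is a retraction as required.
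\end{proof}

The next step makes $G$ fully faithful by gluing two copies of its target. It is inspired by the way Land and Tamme \cite{LT} embed the modules over a fibre product of rings into a lax pullback.

\begin{lem}\label{L:double}
If $\Perf(X)$ is a retract of $\Perf(R)$, then there are a finite-dimensional algebra $R'$ and a fully faithful functor $\Perf(X)\to\Perf(R')$ with a left adjoint.
\end{lem}

\begin{proof}
Write $\cc=\Perf(X)$ and $\cb=\Perf(R)$. By Lemma \ref{L:perfect}, we may assume that $G\colon\cc\to\cb$ has a left adjoint. Choose dg models in which $\cc$ is cofibrant and $G$ is a cofibration. By the homotopy extension property, we may then assume $FG=\mathrm{id}$ strictly. Put $e=GF$, so that $eG=G$ and $Fe=F$.

Let $\cg$ be the gluing of two copies of $\cb$ along the homotopy fibre product
\[
\phi(b_1,b_2)=\cb(b_1,eb_2)\times^h_{\cc(Fb_1,Fb_2)}\cb(eb_1,b_2),
\]
where both maps are induced by $F$. Define a dg functor
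\[
\iota\colon\cc\to\cg,\qquad c\mapsto\big(Gc,\,Gc,\,(1_{Gc},1_{Gc})\big).
\]

\emph{The functor $\iota$ is fully faithful.} Fix $c,c'\in\cc$ and write $\cb(Gc,Gc')=H\oplus J$, where $H=\cc(c,c')$ and $J$ is the kernel of $F$. Then $\phi(Gc,Gc')\cong H\oplus J\oplus J$. The map \eqref{E:gluing} is $(f_1,f_2)\mapsto(f_1-ef_2,\ ef_1-f_2)$. In these coordinates it reads
\[
(h_1,j_1,h_2,j_2)\longmapsto(h_1-h_2,\ j_1,\ -j_2).
\]
It is surjective, and its kernel is the diagonal copy of $H$.

\emph{The functor $\iota$ has a left adjoint.} For $g=(b_1,b_2,\xi)$, the functor $c\mapsto\cg(g,\iota c)$ is obtained by finitely many shifts and cones from
\[
\cb(b_1,Gc),\qquad\cb(b_2,Gc),\qquad\cb(eb_1,Gc),\qquad\cc(Fb_1,c).
\]
All four are corepresentable, since $G$ has a left adjoint.

Finally, compose $\iota$ with the embedding of Lemma \ref{L:gluing}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:SOD}]
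Let $\iota\colon\Perf(X)\to\Perf(R')$ be as in Lemma \ref{L:double}, with left adjoint $\lambda$. This adjunction extends to the unbounded derived categories, where $\iota$ is still fully faithful. Write $\iota=-\otimes_PQ$. The bimodule $Q$ is perfect over $R'$. It is also perfect over $P$, because $Q\cong\Hom_P(\lambda R',P)$. So both $\iota$ and its right adjoint $\Hom_{R'}(Q,-)$ preserve modules with finite-dimensional cohomology. This gives the SOD
\[
\Db(R')=\langle\,\iota\Db(X)^\perp,\ \iota\Db(X)\,\rangle .
\]

Let $M\in\Db(X)$. If $\iota M$ is perfect, then so is $M\cong\lambda\iota M$. Moreover, every morphism $C\to\iota M$ with $C\in\Perf(R')$ factors through $\iota\lambda C\in\iota\Perf(X)$. By Verdier's criterion for subcategories of quotients, $\Dsg(X)\to\Dsg(R')$ is fully faithful.
\end{proof}

\appendix
\section{Checking the conditions in Theorem \ref{T:Main}}\label{S:appendix}

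\begin{lem}\label{L:Hodge}
A variety with isolated singularities is $K_0$-regular if and only if it is seminormal and satisfies \eqref{E:DB}.
\end{lem}

\begin{proof}
The sheaves of $NK$-groups are supported on the finite set $Z$, so the question is local. For the Du Bois complexes over $\Q$, the statement follows from \cite[Theorems 0.1 and 0.4]{CHWW}, see \cite[Section 2.4]{She}. The complex $\underline\Omega^p_{X/\Q}$ has a finite filtration with graded pieces $\Omega^i_{\C/\Q}\otimes\underline\Omega^{p-i}_X$. By induction on $p$, the conditions \eqref{E:DB} over $\Q$ and over $\C$ are equivalent.
\end{proof}

We say that a variety $W$ is of \emph{unit type} if there are finitely many classes in $KH_0(W)$ that induce an equivalence $K(Y)^{\oplus r}\cong KH(Y\times W)$ for every smooth $Y$. A smooth projective variety is of unit type if and only if its diagonal class comes from $K_0(W)\otimes K_0(W)$. Indeed, the latter condition makes its K-motive a summand of a finite sum of unit motives, and such a summand is again a sum of unit motives.

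\begin{lem}\label{L:unit}
Let $X$ be projective with isolated singularities and $K_0$-regular. Let $\widetilde X\to X$ be a resolution that is an isomorphism over $U$, with reduced exceptional locus $E$. If $\widetilde X$ and $E$ are of unit type and $K_0(\widetilde X)\oplus K_0(Z)\to KH_0(E)$ is surjective, then \textup{(G)} holds.
\end{lem}

\begin{proof}
By cdh descent \cite{Hae}, for every smooth $Y$ there is a fibre sequence
\begin{equation}\label{E:cdh}
KH(Y\times X)\to K(Y\times\widetilde X)\oplus K(Y\times Z)\to KH(Y\times E).
\end{equation}
For $Y=\Spec\C$, the second map is a split surjection of finite free $K(\C)$-modules, so its fibre is free. For general $Y$, the second map is the base change of this surjection to $K(Y)$. Thus $X$ is of unit type. Finally, $K_0(X)=KH_0(X)$ by $K_0$-regularity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:surfaces}]
Let $\widetilde X$ be the minimal resolution. If the singularities are rational, then $E$ is a disjoint union of trees of smooth rational curves $E_1,\dots,E_l$, and $\mathrm{CH}_0(\widetilde X)=\mathrm{CH}_0(X)$.

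Assume the three conditions. Rational singularities are Du Bois, and a Du Bois surface has $\mathcal H^1\underline\Omega^1_X=0$ by \cite[Proposition C]{PSV}. The sheaves $\mathcal H^q\underline\Omega^p_X$ vanish for $q\geq2$ for dimension reasons. So (L) holds.

Since $\mathrm{CH}_0(\widetilde X)=\Z$, we have $p_g=q=0$. The group $\Pic(\widetilde X)$ is an extension of $\Cl(X)$ by $\bigoplus\Z E_i$. So it is a unimodular lattice in which the $E_i$ span a primitive sublattice. By \cite[Sections 2 and 4]{GO}, $\widetilde X$ is of unit type. The curve $E$ is of unit type as well, and ranks and degrees identify $KH_0(E)$ with $K_0(Z)\oplus\Z^l$. By primitivity and unimodularity, $\Pic(\widetilde X)\to\Z^l$ is surjective. Lemma \ref{L:unit} gives (G).

Conversely, assume the conditions of Theorem \ref{T:Main}. Then $G_0(X)$ is a summand of $G_0(R)$, so it is free of finite rank. Let $F_0\subseteq F_1\subseteq G_0(X)$ be the filtration by dimension of support. Then $F_1/F_0=\Cl(X)$, and $\mathrm{CH}_0(X)\to F_0$ is surjective with torsion kernel. In particular, $\Cl(X)$ is finitely generated, so $q(\widetilde X)=0$.

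The space $H^2(X,\co_X)$ is a summand of $HH_{-2}(X)$, and hence of $HH_{-2}(R)=0$. The Leray spectral sequence now shows that the singularities are rational. The degree zero part of $\mathrm{CH}_0(\widetilde X)$ is divisible, and it is torsion-free by Roitman's theorem. It therefore embeds into $G_0(X)$, so it vanishes. Finally, $F_0=\Z$ is split off by the Euler characteristic. Hence $\Cl(X)\subseteq G_0(X)/F_0$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:cones}]
The cone is normal, and for $q>0$ we have
\[
\mathcal H^q\underline\Omega^p_X\cong\bigoplus_{m\geq1}H^q(W,\Omega^p_W\otimes\cl^m)\oplus H^q(W,\Omega^{p-1}_W\otimes\cl^m),
\]
see \cite[Section 7]{SVV}. So (L) is equivalent to (ii).

The blow-up of the vertex is a $\mathbb P^1$-bundle over $W$, and its exceptional divisor is a section. So \eqref{E:cdh} gives a decomposition of $K(Y)$-modules
\[
KH(Y\times X)\cong K(Y)\oplus K(Y\times W),
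\]
which is natural in $Y$. If (i) and (ii) hold, then $X$ is therefore of unit type and $K_0$-regular, so (G) holds. Conversely, \eqref{E:strongG} for $Y=W$ gives (i).

The last assertion follows from Theorem \ref{T:Main}. Indeed, $\Dsg(\widehat S)$ is the idempotent completion of $\Dsg(X)$, see \cite[Section 3]{KKP}, and $\Dsg(R)$ is idempotent complete \cite[Corollary 2.4]{Che}.
\end{proof}

\end{document}
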